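\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Optimal smoothing for bilinear corner averages]
{The optimal order of smoothing for bilinear corner averages along plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal order in the smoothing inequality of Christ, Durcik, and Roos for the bilinear average $\int f(x+t,y)g(x,y+t^2)\chi(t)\,dt$. From $L^2\times L^2$ to $L^1$ this order is $1/5$; the best earlier estimate gave $1/20$. Moreover we find the optimal order for all H\"older exponents and for all curves satisfying a curvature condition. We also show that the order for bounded functions is $1/4$ and that it drops if the condition fails.
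\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be an open interval, $\gamma$ a real-valued smooth function on $I$, and $\chi\in C_c^\infty(I)$. The \emph{corner average} along the curve $(t,\gamma(t))$ is the bilinear operator
\[
T(f,g)(x,y)=T_\chi(f,g)(x,y)=\int f(x+t,y)\,g(x,y+\gamma(t))\,\chi(t)\,dt,
\]
where $f,g\in\calS(\R^2)$.

We shall use the following terminology. The exponents $p_1,p_2,p$ always satisfy $1\le p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2$, so that $p$ may be as small as $1/2$. For $s_1,s_2\in\R$, the estimate
\begin{equation}\label{smoothing}
\|T(f,g)\|_{L^p}\le C\,\|\la D_1\ra^{-s_1}f\|_{L^{p_1}}\,\|\la D_2\ra^{-s_2}g\|_{L^{p_2}},
\qquad f,g\in\calS(\R^2),
\end{equation}
is called a \emph{smoothing inequality of order $s_1+s_2$}. Here $\la D_i\ra$ is the Fourier multiplier $(1+\xi_i^2)^{1/2}$. For functions of frequency about $\lambda$ in the indicated variables, \eqref{smoothing} gains the factor $\lambda^{-s_1-s_2}$ over H\"older's inequality.

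For functions of one variable, an inequality of this kind goes back to Bourgain \cite{Bourgain}. Christ--Durcik--Roos \cite{CDR} proved that \eqref{smoothing} holds with some positive order for $\gamma(t)=t^2$ and $p_1=p_2=2$. From this they obtained the boundedness of the triangular Hilbert transform along the parabola and a Roth type theorem for corners. Their inequality and its variants have since been applied to ergodic averages (Christ--Durcik--Kova\v{c}--Roos \cite{CDKR}), to other corner patterns (Chen--Guo \cite{CG}, Bulj--Kova\v{c} \cite{BK}), and to rough singular integrals (Lin--Slav\'ikov\'a \cite{LS}). A version for any number of functions is due to Kosz--Mirek--Peluse--Wan--Wright \cite{KMPWW}.

Explicit orders for $p_1=p_2=2$ came later. Gaitan--Lie \cite[Proposition 11.1]{GL} obtained the decay $\lambda^{-1/75}$ for the parabola. Hsu--Lin \cite{HL} obtained the decay $\lambda^{-1/20}(\log\lambda)^{3/20}$ for a general class of curves, and they characterized the real analytic curves for which some positive order is possible. As far as we know, $1/20$ is the best order in the literature and the optimal order has remained open.

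In this paper we settle this question and two related ones. Firstly, we show that the optimal order on $L^2\times L^2$ is $1/5$. Secondly, we find the optimal order for every pair $(p_1,p_2)$. Thirdly, we treat bounded functions, and there we show that the curvature condition we impose is necessary for the best order.

The results are stated in terms of the following two definitions.

\begin{defn}
We call $\gamma$ \emph{nondegenerate} if none of the functions
\[
\gamma',\qquad \gamma'',\qquad \kappa=\Big(\log\Big|\frac{\gamma''}{(\gamma')^2}\Big|\Big)''
\]
has a zero in $I$.
\end{defn}

These are the curvature conditions of Hsu--Lin \cite{HL}, written for a graph (see Subsection \ref{subsec-kappa}).

\begin{defn}
For $1\le p_1,p_2\le\infty$, we put
\[
s_*(p_1,p_2)=\min\Big\{\frac1{p_1},\ \frac1{p_2},\ \frac1{3p},\ \frac1{2p_1'},\ \frac1{2p_2'},\ \frac15\Big(2-\frac1p\Big)\Big\}.
\]
\end{defn}

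Our main theorem is the following.

\begin{thm}\label{main}
Let $\gamma$ be nondegenerate, $\chi\not\equiv0$, and $1\le p_1,p_2\le\infty$.
\begin{enumerate}
\item If $s_1+s_2<s_*(p_1,p_2)$, then \eqref{smoothing} holds.
\item Conversely, if \eqref{smoothing} holds, then $s_1+s_2\le s_*(p_1,p_2)$.
\end{enumerate}
\end{thm}

We do not decide the borderline case $s_1+s_2=s_*(p_1,p_2)$.

\begin{example}
The function $\gamma(t)=t^d$, $d\in\R\setminus\{0,1\}$, is nondegenerate on $(0,\infty)$, since $\kappa=d/t^2$. The circular arc $\gamma(t)=\sqrt{1-t^2}$ is nondegenerate on $(0,1)$. For all these curves the optimal orders include
\[
s_*(2,2)=\tfrac15,\qquad s_*(3,3)=\tfrac29,\qquad s_*(4,4)=\tfrac16,\qquad s_*(2,4)=\tfrac14 .
\]
The value $1/4$ is the maximum of $s_*$.
\end{example}

For bounded functions we consider the local inequality
\begin{equation}\label{local}
\|T(f,g)\|_{L^1([0,1]^2)}\le C\,\|\la D_1\ra^{-s_1}f\|_{L^\infty}\,\|\la D_2\ra^{-s_2}g\|_{L^\infty}.
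\end{equation}

\begin{thm}\label{main-bounded}
Suppose $\gamma'$ and $\gamma''$ have no zeros in $I$, and let $\chi(t_0)\ne0$.
\begin{enumerate}
\item If $\gamma$ is nondegenerate and $s_1+s_2<1/4$, then \eqref{local} holds.
\item If \eqref{local} holds, then $s_1+s_2\le1/4$. If in addition $\kappa(t_0)=0$, then $s_1+s_2\le1/5$.
\end{enumerate}
\end{thm}

We shall also obtain the optimal order for the average of $f(x+t,y)g(x,y+t^2)$ over $0\le t\le1$, which is the one that occurs in ergodic theory.

The positive results rest on an estimate on $L^2\times L^4$ with decay $\lambda^{-1/4}$, up to a logarithm. The order $1/5$ comes from interpolating it with an estimate on $L^1\times L^1$. In the first estimate we eliminate two of the three functions of the dual form by the Cauchy--Schwarz inequality. Such eliminations are used in Christ--Li--Tao--Thiele \cite{CLTT} and Gressman--Xiao \cite{GX}, and for corners over finite fields in Han--Lacey--Yang \cite{HLY} and Lim \cite{Lim}. In our case they lead to an oscillatory integral operator with folds, whose norm is too large for our purpose. The point is that only the off-diagonal part of its square is needed, and this part can be estimated without loss. We treat the folds by decomposing according to the size of the mixed derivative of the phase, as in Phong--Stein \cite{PS}. In the second estimate we classify points by their densities at finitely many scales, a device familiar from fractal geometry (see, e.g., Keleti--Shmerkin \cite{KS}).

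The paper is arranged as follows. Section \ref{sec-prelim} fixes notation and recalls two known theorems. Section \ref{sec-fold} contains the estimate for oscillatory integrals with folds. In Section \ref{sec-main} we prove part (1) of Theorems \ref{main} and \ref{main-bounded} and treat the average over $[0,1]$. In Section \ref{sec-sharp} we prove part (2) of both theorems.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notations}

We write $A\lesssim B$ if $A\le CB$ with a constant independent of the functions and of the scale parameters, and $A\approx B$ if $A\lesssim B\lesssim A$. The conjugate exponent of $q$ is $q'$, and $\la u\ra=(1+|u|^2)^{1/2}$. The Fourier transform is $\widehat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$. Convolution in the $i$th variable is denoted by $*_i$. For $\delta>0$ we put $\omega_\delta(u)=\delta^{-1}\la u/\delta\ra^{-2}$.

Fix an even $\beta\in C_c^\infty(\R)$ that equals $1$ on $[-1,1]$, is supported in $[-2,2]$, and is nonincreasing on $[0,\infty)$. Put $\psi=\beta-\beta(2\,\cdot)\ge0$, $\psi_0=\beta$, and $\psi_j=\psi(2^{-j}\cdot)$ for $j\ge1$. Thus $\sum_{j\ge0}\psi_j=1$. We write $\Delta_j^{(i)}=\psi_j(D_i)$.

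\subsection{Two known theorems}

The first is H\"ormander's theorem \cite{Hormander} (see also \cite[Chapter IX]{Stein}). Let $R\subset\R^2$ be a square, $w\in C_c^\infty(R)$, and let $\Phi\in C^\infty(R)$ be real-valued with $|\Phi_{uv}|\ge c>0$. Then, for $\tau>0$, the operator with kernel $e^{i\tau\Phi(u,v)}w(u,v)$ has norm at most $C\tau^{-1/2}$ on $L^2(\R)$. The constant depends only on $R$, $w$, $c$, and bounds for finitely many derivatives of $\Phi$.

The second is the bilinear Riesz--Thorin theorem, in which the target exponents may be less than $1$ (see \cite[Section 7.2]{Grafakos}). If a bilinear operator has norms $M_0$ and $M_1$ for two triples of Lebesgue exponents and $0<\theta<1$, then its norm is at most $M_0^{1-\theta}M_1^\theta$ for the triple whose reciprocals are the corresponding convex combinations.

\subsection{The function $\kappa$}\label{subsec-kappa}

Suppose $\gamma'\gamma''\neq0$. We put
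\[
r=\log|\gamma'|,\qquad z=r'=\gamma''/\gamma',\qquad \Gamma(t)=(-t,\gamma(t)),\qquad \mathbf c=\Gamma'/z .
\]
Then $\kappa=(z'/z-z)'$. With $A=1/z$ we have $\mathbf c'=(-A',(A'+1)\gamma')$ and $\kappa=-((A'+1)/A)'$. Differentiating once more, and using $\gamma'''/\gamma''=z'/z+z$, we obtain
\begin{equation}\label{identities}
\det(\mathbf c',\mathbf c'')=-\frac{(\gamma')^2}{\gamma''}\,\kappa,
\qquad
r'''-\frac{r''\gamma'''}{\gamma''}=z\kappa .
\end{equation}
Up to a reflection, $\mathbf c$ is the characteristic curve of \cite{HL}, and $\kappa\ne0$ says that it has nonzero curvature.

The function $\kappa$ associated with the inverse function $\gamma^{-1}$ takes the value $\kappa(t)/\gamma'(t)^2$ at $\gamma(t)$. Hence $\gamma^{-1}$ is nondegenerate whenever $\gamma$ is. By taking $\gamma(t)$ as the variable of integration and exchanging $x$ and $y$, we can therefore exchange the roles of $f$ and $g$ in any estimate valid for all nondegenerate curves.

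\section{Oscillatory integrals with folds}\label{sec-fold}

In this section we estimate the part of an operator $S^*S$ that lies at distance $\sigma$ from the diagonal, where $S$ is an oscillatory integral operator with at most fold singularities. We then check that the phase needed in the next section is of this type.

\begin{prop}\label{fold}
Let $\Omega\subset\R^2$ be a bounded convex open set. Let $\phi\in C^\infty(\R^2)$ be real-valued with bounded derivatives, and suppose that for some $c>0$ one of the following holds throughout $\Omega$:
\begin{equation}\label{alternative}
\mathrm{(i)}\ \ |\phi_{uv}|\ge c;\qquad\qquad \mathrm{(ii)}\ \ |\phi_{uuv}|\ge c\ \text{ and }\ |\phi_{uvv}|\ge c .
\end{equation}
Let $0<\sigma\le1$ and $a\in C_c^\infty(\R^3)$. Suppose that $|\partial^\alpha a|\lesssim\sigma^{-|\alpha|}$ for each $\alpha$, and that $(u,v),(u',v)\in\Omega$ and $|u-u'|\approx\sigma$ whenever $(u,u',v)\in\supp a$. Then, for $\tau>0$, the operator with kernel
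\[
K(u,u')=\int e^{i\tau(\phi(u,v)-\phi(u',v))}a(u,u',v)\,dv
\]
has norm $\lesssim(\tau\sigma)^{-1}$ on $L^2(\R)$. The constant depends only on $\Omega$, $c$, and the bounds assumed for $\phi$ and $a$.
\end{prop}

\begin{proof}
The derivative of the phase with respect to $v$ is $\tau(u-u')q$, where
\[
q(u,u',v)=\int_0^1\phi_{uv}(u'+\theta(u-u'),v)\,d\theta .
\]
By Schur's test, a kernel supported in $|u-u'|\lesssim\sigma$ satisfies the desired estimate if it is $O((\tau\sigma^2)^{-1})$. In case (i) we have $|q|\ge c$ on $\supp a$, and one integration by parts gives this bound.

Assume (ii). Then $|\partial_vq|\ge c$ wherever $(u,v),(u',v)\in\Omega$. Take a small $c_1>0$ and write $a=\sum_{j\ge0}a_j$ with $a_j=a\,\psi_j(q/(c_1\sigma))$. Let $K_j$ be the corresponding kernels. The $a_j$ satisfy the same derivative bounds as $a$, uniformly in $j$.

Let $j\ge1$. On $\supp a_j$ we have $|q|\approx2^j\sigma$, and for fixed $u,u'$ this confines $v$ to a set of measure $O(2^j\sigma)$. Each integration by parts in $v$ gains a factor $(2^j\tau\sigma^3)^{-1}$. Hence
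\[
\sum_{j\ge1}|K_j|\lesssim\sum_{j\ge1}2^j\sigma\min\{1,(2^j\tau\sigma^3)^{-2}\}\lesssim(\tau\sigma^2)^{-1},
\]
which suffices.

It remains to treat $K_0$. By (ii), both $\phi_{uv}(u,v)$ and $\phi_{uv}(u',v)$ differ from $q$ by at least $c|u-u'|/2$ and by at most $O(\sigma)$. Thus, if $c_1$ is small enough,
\begin{equation}\label{hessian}
|\phi_{uv}(u,v)|\approx|\phi_{uv}(u',v)|\approx\sigma\qquad\text{on }\supp a_0 .
\end{equation}
We split $a_0$ by a smooth partition of unity subordinate to a lattice of cubes of side $c_2\sigma$. We choose $c_2$ so small that \eqref{hessian} persists on the double of each cube that meets $\supp a_0$.

Consider one piece. We write its amplitude as the inverse Fourier transform of a function with $L^1$ norm $O(1)$, and insert bump functions of $(u,v)$ and of $(u',v)$ adapted to the doubled cube. This expresses the operator as an average of operators $S_2^*S_1$ composed with modulations. Each $S_i$ has the phase $\tau\phi$ and is localized to a square of side $\approx\sigma$ on which $|\phi_{uv}|\approx\sigma$. Let $(u_0,v_0)$ be the center of this square. The function
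\[
\sigma^{-3}\big(\phi(u,v)-\phi(u,v_0)-\phi(u_0,v)+\phi(u_0,v_0)\big)
\]
has bounded derivatives in the variables $(u-u_0)/\sigma$ and $(v-v_0)/\sigma$, and its mixed derivative has size $\approx1$. By H\"ormander's theorem, $\|S_i\|\lesssim\sigma(\tau\sigma^3)^{-1/2}=(\tau\sigma)^{-1/2}$. So each piece has norm $O((\tau\sigma)^{-1})$.

Finally, let $u$ range over an interval of length $O(\sigma)$. On $\supp a_0$, the variable $u'$ then ranges over an interval of length $O(\sigma)$. The same is true of $v$, by \eqref{hessian}, the bound $|\phi_{uvv}|\ge c$, and the convexity of $\Omega$. Thus each $u$-interval, and likewise each $u'$-interval, occurs in $O(1)$ pieces. The Cauchy--Schwarz inequality now gives the bound $(\tau\sigma)^{-1}$ for the sum of the pieces.
\end{proof}

For small $\rho$ we put
\[
U_\rho(t,v)=v\int_0^1\gamma'(t+\theta\rho v)\,d\theta,
\qquad\text{so that}\quad \gamma(t+\rho v)=\gamma(t)+\rho\,U_\rho(t,v).
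\]

\begin{prop}\label{phase}
Let $\gamma$ be nondegenerate and $t_0\in I$. There exist $\rho_0,\epsilon_0,c>0$ such that the following hold for $|\rho|\le\rho_0$ on each of the convex sets
\[
\Omega_\pm=\{(u,v): 1/3<\pm v<3,\ |u/v-\gamma'(t_0)|<\epsilon_0\}.
\]
\begin{enumerate}
\item The equation $U_\rho(t,v)=u$ has a unique solution $t=\Theta_\rho(u,v)$ near $t_0$. It is smooth in $(\rho,u,v)$ in a neighborhood of $[-\rho_0,\rho_0]\times\overline{\Omega_\pm}$, and $|\partial_u\Theta_\rho|\approx1$.
\item For each unit vector $e\in\R^2$, the function $\phi=e\cdot\Gamma(\Theta_\rho)$ satisfies one of the alternatives in \eqref{alternative}.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) follows from the implicit function theorem, since $\gamma''\ne0$. For (2), by uniform continuity, it is enough to verify \eqref{alternative} for $\rho=0$ on the segments $u/v=\gamma'(t_0)$, with a constant independent of $e$.

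For $\rho=0$ we have $\gamma'(\Theta_0)=u/v$. Hence $\phi=P(\log|u/v|)$, where $P$ is defined by $P(r(t))=e\cdot\Gamma(t)$. Thus
\[
\phi_{uv}=-\frac{P''}{uv},\qquad \phi_{uuv}=-\frac{P'''-P''}{u^2v},\qquad \phi_{uvv}=\frac{P'''+P''}{uv^2}.
\]
We have $P'(r(t))=e\cdot\mathbf c(t)$. Therefore $P''$ and $P'''$ can vanish simultaneously at $r(t_0)$ only if $e\cdot\mathbf c'(t_0)=e\cdot\mathbf c''(t_0)=0$. This is excluded by \eqref{identities}. By compactness, $|P''|+|P'''|\ge c_0>0$ at $r(t_0)$ for all $e$. If $|P''|\ge c_0/4$, we obtain (i). Otherwise $|P'''\pm P''|\ge c_0/2$, and we obtain (ii).
\end{proof}

\section{Main results}\label{sec-main}

\subsection{Key proposition}

All the decay in our theorems comes from the next estimate. Notice that it puts no condition on the frequencies of $f$.

\begin{prop}\label{key}
Let $\gamma$ be nondegenerate and $\lambda\ge2$. If $\widehat g(\xi)=0$ for $|\xi_2|<\lambda$, then
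\[
\|T(f,g)\|_{L^{4/3}}\lesssim\lambda^{-1/4}(\log\lambda)^{3/4}\,\|f\|_{L^2}\|g\|_{L^4}.
\]
\end{prop}

\begin{proof}
By a partition of unity, we may assume that $\chi$ is real-valued and supported in an interval of small length $\ell$ centered at a point $t_0$. The required smallness depends on the constants in Proposition \ref{phase}. Let $\|f\|_{L^2}=\|g\|_{L^4}=\|h\|_{L^4}=1$ and $\Lambda=\int T(f,g)h$.

\smallskip
\emph{Elimination of $f$ and $h$.}
We take $X=x+t$ as a new variable and apply the Cauchy--Schwarz inequality in $(X,y)$. This gives
\[
|\Lambda|^2\le\int h(x,y)\overline{h(x',y)}\,B(x,x',y)\,dx\,dx'\,dy,
\]
where
\[
B(x,x',y)=\int g(x,y+\gamma(t))\,\overline{g(x',y+\gamma(t+x-x'))}\,\chi(t)\chi(t+x-x')\,dt .
\]
We insert the partition
\[
1=\beta(\lambda^{1/2}(x-x'))+\sum_\sigma\psi((x-x')/\sigma),\qquad \sigma=2^k\lambda^{-1/2},\ k\ge1 .
\]
Only the $O(\log\lambda)$ values $\sigma\le2\ell$ contribute. The first term contributes $O(\lambda^{-1/2})$ by H\"older's inequality. Since
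\[
\int\psi((x-x')/\sigma)\,|h(x,y)h(x',y)|^2\,dx\,dx'\,dy\lesssim\sigma,
\]
a second use of the Cauchy--Schwarz inequality gives
\[
|\Lambda|^2\lesssim\lambda^{-1/2}+\sum_\sigma(\sigma J_\sigma)^{1/2},
\qquad J_\sigma=\int\psi((x-x')/\sigma)\,|B|^2\,dx\,dx'\,dy .
\]
It is therefore sufficient to prove
\begin{equation}\label{Jsigma}
J_\sigma\lesssim(\lambda\sigma)^{-1}\log\lambda .
\end{equation}

We write $|B|^2=B\overline B$, denoting the variable of integration by $t+d$ in $B$ and by $t$ in $\overline B$. We insert
\[
1=\beta(\lambda\sigma^2d)+\sum_\rho\psi(d/\rho),\qquad\rho=2^k(\lambda\sigma^2)^{-1},\ k\ge1 .
\]
By H\"older's inequality in $(x,y)$, the first term contributes $O(\sigma\cdot(\lambda\sigma^2)^{-1})=O((\lambda\sigma)^{-1})$. Let $J_{\sigma,\rho}$ be the term with index $\rho$. Only the $O(\log\lambda)$ values $\rho\le2\ell$ occur. So \eqref{Jsigma} will follow from
\begin{equation}\label{Jsigmarho}
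|J_{\sigma,\rho}|\lesssim(\lambda\sigma)^{-1}.
\end{equation}
From now on we write $\mu=\lambda\rho$. Notice that $\mu\ge\sigma^{-2}\ge1$.

\smallskip
\emph{Reduction to operators on the line.}
Take $\omega\in\calS(\R)$ such that $\supp\widehat\omega\subset[-1/2,1/2]$ and $|\omega(u)|\ge1$ for $(u,v)\in\Omega_\pm$. Set
\[
G(x,Y,u)=\omega(u)\,g(x,Y+\rho u)\,\overline{g(x,Y)} .
\]
Then $\|G\|_{L^2(\R^3)}\lesssim1$. By the assumption on $g$, the Fourier transform of $G$ in $u$ is supported in $\{|\eta|\ge\mu/2\}$.

We substitute $d=\rho v$, $t'=t+x-x'$, and $X=x+t$, and abbreviate $u=U_\rho(t,v)$ and $u'=U_\rho(t',v)$. Then
\[
J_{\sigma,\rho}=\rho\int G(X-t,y+\gamma(t),u)\,\overline{G(X-t',y+\gamma(t'),u')}\;b\;dX\,dy\,dt\,dt'\,dv,
\]
where
\[
b=\frac{\psi((t'-t)/\sigma)\,\psi(v)\,\chi(t)\chi(t+\rho v)\chi(t')\chi(t'+\rho v)}{\omega(u)\overline{\omega(u')}} .
\]
If $\ell$ is small, then $\rho\le\rho_0$, and on $\supp b$ the points $(u,v)$ and $(u',v)$ lie in $\Omega_+$ or $\Omega_-$ according to the sign of $v$.

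Let $G_\zeta(u)$ be the Fourier transform of $G$ in its first two variables, evaluated at $\zeta\in\R^2$. We apply Plancherel's theorem in $(X,y)$ and change variables from $(t,t')$ to $(u,u')$. We obtain
\begin{equation}\label{diagonalized}
J_{\sigma,\rho}=\frac{\rho}{(2\pi)^2}\int_{\R^2}\iint K_\zeta(u,u')\,G_\zeta(u)\overline{G_\zeta(u')}\,du\,du'\,d\zeta
\end{equation}
with
\[
K_\zeta(u,u')=\int e^{i\zeta\cdot(\Gamma(\Theta_\rho(u,v))-\Gamma(\Theta_\rho(u',v)))}\,a(u,u',v)\,dv,
\]
where $a=b\,|\partial_u\Theta_\rho(u,v)\,\partial_u\Theta_\rho(u',v)|$. By Proposition \ref{phase} (1), we have $|u-u'|\approx|t-t'|\approx\sigma$ on $\supp a$, and $|\partial^\alpha a|\lesssim\sigma^{-|\alpha|}$ uniformly in $\rho$.

\smallskip
\emph{The estimate for fixed $\zeta$.}
We claim that
\begin{equation}\label{fixedzeta}
\Big|\iint K_\zeta(u,u')\,G_\zeta(u)\overline{G_\zeta(u')}\,du\,du'\Big|\lesssim(\mu\sigma)^{-1}\|G_\zeta\|_{L^2}^2 .
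\end{equation}
Fix $c_3>0$ such that $c_3|\partial_u(\Gamma\circ\Theta_\rho)|\le1/4$ on $\Omega_\pm$.

Suppose $|\zeta|\ge c_3\mu$. We treat the two signs of $v$ separately and apply Propositions \ref{fold} and \ref{phase} with $\tau=|\zeta|$ and $e=\zeta/|\zeta|$. Here the phase is extended to $\R^2$ by a fixed cutoff function. This gives \eqref{fixedzeta}.

Suppose $|\zeta|<c_3\mu$. For $|\eta|\ge\mu/2$, the $u$-derivative of $\eta u+\zeta\cdot\Gamma(\Theta_\rho(u,v))$ has size at least $|\eta|/2$, and its higher derivatives are $O(|\eta|)$. Four integrations by parts, together with $\sigma\ge\mu^{-1/2}$, give
\[
\Big|\int K_\zeta(u,u')e^{i\eta u}\,du\Big|\lesssim(|\eta|\sigma)^{-4}\lesssim|\eta|^{-2}.
\]
Since $\widehat{G_\zeta}$ is supported in $\{|\eta|\ge\mu/2\}$, it follows that
\[
\Big|\int K_\zeta(u,u')G_\zeta(u)\,du\Big|\lesssim\mu^{-3/2}\|G_\zeta\|_{L^2}.
\]
As $u'$ ranges over a bounded set, we again obtain \eqref{fixedzeta}.

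Now \eqref{diagonalized} and \eqref{fixedzeta} yield $|J_{\sigma,\rho}|\lesssim\rho(\mu\sigma)^{-1}=(\lambda\sigma)^{-1}$, which is \eqref{Jsigmarho}. This completes the proof.
\end{proof}

\subsection{An estimate on $L^1\times L^1$}

The next proposition gives no decay. It is needed because the pair $(2,2)$ lies between the pairs with $p=4/3$ and the pair $(1,1)$.

\begin{prop}\label{L1}
Suppose $\gamma'\gamma''\ne0$ and $\chi\ge0$. For $\epsilon>0$, $0<\delta\le1$, and nonnegative $f,g$,
\[
\|T(\omega_\delta*_1f,\ \omega_\delta*_2g)\|_{L^{1/2}}\le C_\epsilon\,\delta^{-\epsilon}\|f\|_{L^1}\|g\|_{L^1}.
\]
\end{prop}

\begin{proof}
Fix $L\in\N$; the constants below may depend on $L$. Let $H$ be the least positive integer with $2^{-LH}\le\delta$, so that $2^H\le2\delta^{-1/L}$. Put $\delta_l=2^{-lH}$ for $0\le l\le L$. Let $E_l$ be the operator of averaging over dyadic intervals of length $\delta_l$. It acts in the first variable on first arguments of $T$ and in the second variable on second arguments.

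We have $\omega_\delta*_1f\lesssim E_L(\omega_\delta*_1f)$, and similarly for $g$. Since $L$ is arbitrary, it suffices to prove
\begin{equation}\label{L1goal}
\int T(f,g)^{1/2}\lesssim H^{2L+2}\,2^{H/2}\,(\|f\|_{L^1}\|g\|_{L^1})^{1/2}
\end{equation}
for nonnegative $f=E_Lf$ and $g=E_Lg$. We cut $f$ and $g$ into pieces supported in dyadic unit squares. Each piece interacts with $O(1)$ others. By the subadditivity of the square root and the Cauchy--Schwarz inequality, we may thus assume that $f$ and $g$ are supported in dyadic unit squares $Q_1$ and $Q_2$. We may also assume that $\|f\|_{L^1}=\|g\|_{L^1}=1$.

\smallskip
\emph{A bilinear bound.}
Let $F'=E_LF'$ and $G'=E_LG'$ be nonnegative $L^2$ functions, and let $\chi'\in C_c^\infty(I)$. We claim that
\begin{equation}\label{radon}
\Big|\int T_{\chi'}(F',G')\Big|\lesssim2^{H/2}\sum_{l=0}^L\delta_l^{1/2}\,\|E_lF'\|_{L^2}\|E_lG'\|_{L^2},
\end{equation}
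and that this remains true if $F'$ and $G'$ are translated on the left hand side.

Indeed, by Plancherel's theorem and van der Corput's lemma, the left hand side is at most a constant times $\int|\widehat{F'}(\xi)\widehat{G'}(-\xi)|\la\xi\ra^{-1/2}d\xi$. This integral is unchanged by translations. We split it at $|\xi|=\delta_l^{-1}$, $0\le l<L$. Since $F'\ge0$, we have
\[
\|\widehat{F'}\|_{L^2(|\xi|\le1/\delta_l)}\lesssim\|\omega_{\delta_l}*_1F'\|_{L^2}\lesssim\|E_lF'\|_{L^2},
\]
and similarly for $G'$. This treats the bounded regions. In the region $|\xi|>\delta_{L-1}^{-1}$ we use $F'=E_LF'$ and $G'=E_LG'$. This proves \eqref{radon}.

\smallskip
\emph{Classification by densities.}
Put $m(y)=\int f(x,y)\,dx$, $n(x)=\int g(x,y)\,dy$, and
\[
F=\one_{Q_1}(1+f/m),\qquad G=\one_{Q_2}(1+g/n),\qquad W(x,y)=(m(y)n(x))^{1/2},
\]
with $0/0=0$. Then $T(f,g)^{1/2}\le W\,T(F,G)^{1/2}$. Moreover $\int mF\le2$ and $1\le E_lF\le2\delta_l^{-1}$ on $Q_1$, and the same holds for $n$ and $G$ on $Q_2$.

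For sequences $(a_l)_{l=0}^L$ and $(b_l)_{l=0}^L$ of powers of $2$ and for $0\le k\le L$, define
\begin{align*}
A_k&=\{a_l\le E_lF<2a_l\ \text{ for all } l\le k\},\\
B_k&=\{b_l\le E_lG<2b_l\ \text{ for all } l\le k\}.
\end{align*}
The set $A_k$ is a union of horizontal dyadic intervals of length $\delta_k$, and $B_k$ is a union of vertical ones. As the sequences vary, the sets $A_L$ and $B_L$ partition $Q_1$ and $Q_2$ into $O(H^{L+1})$ parts. Thus \eqref{L1goal} follows once we prove, for fixed sequences,
\begin{equation}\label{oneclass}
\int W\,Z^{1/2}\lesssim2^{H/2},\qquad Z=T(F\one_{A_L},G\one_{B_L}).
\end{equation}
Let $M=\max_l\delta_la_lb_l$, and let $k$ be an index at which the maximum is attained.

First take $F'=m^{1/2}F\one_{A_L}$ and $G'=n^{1/2}G\one_{B_L}$. Since $A_L\subset A_l$, we have $E_l(F\one_{A_L})\le2a_l$. Hence $\|E_lF'\|_{L^2}^2\le2a_l\int mF\le4a_l$, and likewise $\|E_lG'\|_{L^2}^2\le4b_l$. By \eqref{radon},
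\begin{equation}\label{mass}
\int WZ\lesssim2^{H/2}M^{1/2}.
\end{equation}

Next take $F'=m^{1/2}a_k\one_{A_k}$ and $G'=n^{1/2}b_k\one_{B_k}$. Since $a_k\one_{A_k}\le E_k(F\one_{A_k})$, the same reasoning gives $\|E_lF'\|_{L^2}^2\le4a_{\min\{l,k\}}$, and similarly for $G'$. So the right hand side of \eqref{radon} is again $O(2^{H/2}M^{1/2})$.

Suppose $Z(x,y)>0$. Then $(x+t,y)\in A_k$ and $(x,y+\gamma(t))\in B_k$ for some $t\in\supp\chi$. If $c>0$ is small and $|t'-t|\le c\delta_k$, there are $i,j\in\{-1,0,1\}$ such that
\[
(x+t'+i\delta_k,y)\in A_k,\qquad(x,y+\gamma(t')+j\delta_k)\in B_k .
\]
Choose $\chi'\ge0$ equal to $1$ in a neighborhood of $\supp\chi$. On the set $\{Z>0\}$ we then have
\[
\sum_{i,j}T_{\chi'}\big(F'(\cdot+i\delta_k,\cdot),\,G'(\cdot,\cdot+j\delta_k)\big)\gtrsim W\delta_ka_kb_k=WM .
\]
Integrating and using \eqref{radon}, we obtain
\begin{equation}\label{support}
\int_{\{Z>0\}}W\lesssim2^{H/2}M^{-1/2}.
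\end{equation}
The Cauchy--Schwarz inequality, \eqref{mass}, and \eqref{support} give \eqref{oneclass}.
\end{proof}

\subsection{Proof of Theorems \ref{main} (1) and \ref{main-bounded} (1)}

\begin{proof}
For $j,k\ge0$, put $T_{j,k}(f,g)=T(\Delta^{(1)}_jf,\Delta^{(2)}_kg)$. We can write
\[
T_{j,k}(f,g)(x,y)=\iint f(x+u,y)\,g(x,y+v)\,K_{j,k}(u,v)\,du\,dv,
\]
where
\[
\widehat{K_{j,k}}(\xi)=\psi_j(\xi_1)\psi_k(\xi_2)\int e^{-i(t\xi_1+\gamma(t)\xi_2)}\chi(t)\,dt .
\]
Since $|\gamma'|\approx1$ on $\supp\chi$, the phase is nonstationary when $|j-k|>C_0$ with $C_0$ large. In that case $|K_{j,k}(u,v)|\lesssim2^{-N\max\{j,k\}}\omega_1(u)\omega_1(v)$ for every $N$. H\"older's inequality then gives
\begin{equation}\label{offdiag}
\|T_{j,k}\|_{L^{p_1}\times L^{p_2}\to L^p}\lesssim2^{-N\max\{j,k\}},\qquad|j-k|>C_0 .
\end{equation}

For $|j-k|\le C_0$, we shall show that, for every $\epsilon>0$,
\begin{equation}\label{diag}
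\|T_{j,k}\|_{L^{p_1}\times L^{p_2}\to L^p}\lesssim2^{-j(s_*(p_1,p_2)-\epsilon)} .
\end{equation}
Consider the following six points $(1/p_1,1/p_2)$:
\begin{gather*}
O=(0,0),\qquad V_1=(1,0),\qquad V_2=(0,1),\qquad V=(1,1),\\
P_1=(1/2,1/4),\qquad P_2=(1/4,1/2).
\end{gather*}
At $O,V_1,V_2$, the norm of $T_{j,k}$ is $O(1)$ by the inequalities of Minkowski and H\"older. At $V$ it is $O(2^{j\epsilon})$ by Proposition \ref{L1} with $\delta=2^{-j}$ and with a smooth majorant of $|\chi|$. At $P_1$ it is $O(2^{-j(1/4-\epsilon)})$ by Proposition \ref{key}. The same holds at $P_2$ by the symmetry described in Subsection \ref{subsec-kappa}.

The unit square is the union of the six triangles in the table below. Under each triangle we list the affine function that equals $1/4$ at its vertices among $P_1,P_2$ and $0$ at its other vertices.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c}
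OV_2P_2&OV_1P_1&OP_1P_2&V_1VP_1&V_2VP_2&VP_1P_2\\ \hline
\frac1{p_1}&\frac1{p_2}&\frac1{3p}&\frac1{2p_1'}&\frac1{2p_2'}&\frac15\big(2-\frac1p\big)
\end{array}
\]
Each of these functions is at least $s_*(p_1,p_2)$. Interpolation in each triangle therefore proves \eqref{diag}.

Let $\widetilde\Delta_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1}$, with $\Delta_{-1}=0$. Then $T_{j,k}(f,g)=T_{j,k}(\widetilde\Delta^{(1)}_jf,\widetilde\Delta^{(2)}_kg)$. For $1\le q\le\infty$ and $s\in\R$, we have
\[
\|\widetilde\Delta^{(i)}_jf\|_{L^q}\lesssim2^{js}\|\la D_i\ra^{-s}f\|_{L^q}.
\]
If $s_1+s_2<s_*(p_1,p_2)$, we can thus sum \eqref{offdiag} and \eqref{diag}, using the subadditivity of $\|\cdot\|_{L^p}^{\min\{1,p\}}$. This proves Theorem \ref{main} (1).

For Theorem \ref{main-bounded} (1), take a sufficiently large fixed square $Q$ centered at the origin. If $|j-k|\le C_0$, then on $[0,1]^2$ we have
\[
T_{j,k}(f,g)=T_{j,k}(\one_Qf,\one_Qg)+O(2^{-j}\|f\|_{L^\infty}\|g\|_{L^\infty}).
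\]
By \eqref{diag} at $P_1$, the $L^1([0,1]^2)$ norm of this function is $O(2^{-j(1/4-\epsilon)}\|f\|_{L^\infty}\|g\|_{L^\infty})$. We sum as before.
\end{proof}

\subsection{The average over $[0,1]$}

For the parabola, the cutoff function may be removed when $p\ge1$.

\begin{cor}\label{ergodic}
Let $p\ge1$, $\epsilon>0$, and $\lambda\ge2$. Suppose that $\widehat f(\xi)=0$ for $|\xi_1|<\lambda$ or that $\widehat g(\xi)=0$ for $|\xi_2|<\lambda$. Then
\[
\Big\|\int_0^1f(x+t,y)\,g(x,y+t^2)\,dt\Big\|_{L^p}\lesssim\lambda^{-s_*(p_1,p_2)+\epsilon}\|f\|_{L^{p_1}}\|g\|_{L^{p_2}} .
\]
The number $s_*(p_1,p_2)$ cannot be replaced by a larger one.
\end{cor}

\begin{proof}
If $s_*(p_1,p_2)=0$, the estimate is trivial. Otherwise let $0<s<s_*(p_1,p_2)$, and let $\chi$ be the restriction of $\psi$ to $(0,\infty)$. Normalize the norms of $f$ and $g$ to be $1$. Theorem \ref{main} with $(s_1,s_2)=(s,0)$ or $(0,s)$ gives $\|T_\chi(f,g)\|_{L^p}\lesssim\lambda^{-s}$ under our frequency assumption, for any $\lambda>0$.

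We have $\one_{(0,1]}=\chi\one_{(0,1]}+\sum_{j\ge1}\chi(2^j\cdot)$. By parabolic scaling, the $j$th term contributes $O(2^{-j}(4^{-j}\lambda)^{-s})$. These bounds are summable since $s<1/4$.

For the first term, let $\theta$ be a mollification of $\one_{[0,1]}$ at scale $1/\lambda$, so that $\|\widehat\theta\|_{L^1}\lesssim\log\lambda$. Replacing $\one_{(0,1]}(t)$ by $\theta(t)$ or by $\theta(t^2)$ causes an error $O(1/\lambda)$. We use the former if the assumption is on $g$ and the latter if it is on $f$, and we expand $\theta$ in its Fourier integral. The factor $e^{i\nu t}=e^{i\nu(x+t)}e^{-i\nu x}$, respectively $e^{i\nu t^2}=e^{i\nu(y+t^2)}e^{-i\nu y}$, is absorbed by the output and by the function that carries no assumption. So this term is $O(\lambda^{-s}\log\lambda)$.

The last assertion is proved at the end of Subsection \ref{subsec-knapp}.
\end{proof}

\section{Sharpness of the theorems}\label{sec-sharp}

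In this section we assume only that $\gamma'\gamma''\ne0$. We fix $t_0$ with $\chi(t_0)\ne0$ and normalize $\chi(t_0)=1$.

Our test functions have the form $f=Ae^{i\lambda\varphi}$ with $\lambda$ large. Here $\varphi$ is a fixed real-valued smooth function, $A$ is supported in a fixed compact set on which $\partial_1\varphi\ne0$, and $|\partial_1^kA|\lesssim\lambda^{k/2}$ for each $k$. By integration by parts, the Fourier transform of $f$ in the first variable and its $\xi_1$-derivatives are $O((\lambda+|\xi_1|)^{-N})$ outside a region $|\xi_1|\approx\lambda$. Hence, if $|\supp A|\lesssim V$ with $V\gtrsim\lambda^{-1}$, then
\begin{equation}\label{testnorm}
\|\la D_1\ra^{-s}f\|_{L^q}\lesssim\lambda^{-s}V^{1/q},\qquad s\in\R,\quad1\le q\le\infty .
\end{equation}
The same applies to $g$ and the second variable.

For two phases $\varphi_1,\varphi_2$, we write
\[
\Phi(x,y,t)=\varphi_1(x+t,y)+\varphi_2(x,y+\gamma(t)).
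\]

\subsection{Sharpness of $s_*(p_1,p_2)$}\label{subsec-knapp}

All six necessary conditions come from one pair of phases.

\begin{prop}\label{resonant}
There exist real-valued smooth functions $\varphi_1$ near $(t_0,0)$ and $\varphi_2$ near $(0,\gamma(t_0))$ such that $\partial_1\varphi_1\ne0$, $\partial_2\varphi_2\ne0$, and
\[
|\partial_t\Phi(x,y,t)|\lesssim|xy|\,(|x|+|y|)\qquad\text{near }(0,0,t_0).
\]
\end{prop}

\begin{proof}
Recall that $r=\log|\gamma'|$. Choose a function $b_0$ with $b_0'(\gamma(t))\gamma''(t)=-r''(t)$. Define $a$ and $b$ by
\begin{align*}
a(X,y)&=r(X)+b_0(y+\gamma(X)),\\
b(x,\gamma(t))&=r(x+t)-r(t)+b_0(\gamma(x+t)).
\end{align*}
The function $E(x,y,t)=a(x+t,y)-b(x,y+\gamma(t))-r(t)$ vanishes when $x=0$ and when $y=0$. Moreover,
\[
E_{xy}(0,0,t)=b_0''\gamma'-\frac{r''+b_0''(\gamma')^2+b_0'\gamma''}{\gamma'}=0,
\]
where the derivatives of $b_0$ are evaluated at $\gamma(t)$. Hence $|E|\lesssim|xy|(|x|+|y|)$. Take $\varphi_1,\varphi_2$ with $\partial_1\varphi_1=e^a$ and $\partial_2\varphi_2=-(\operatorname{sgn}\gamma')e^b$. Then $\partial_t\Phi=e^{b+r}(e^E-1)$, and the estimate follows.
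\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Put
\[
w_1(X,y)=\gamma^{-1}(y+\gamma(X))-t_0,\qquad w_2(x,Y)=x+\gamma^{-1}(Y)-t_0 .
\]
The functions $w_1(x+t,y)$ and $w_2(x,y+\gamma(t))$ agree when $xy=0$, so they differ by $O(|xy|)$. Their $t$-derivatives are close to $1$ near $(0,0,t_0)$.

Let $c>0$ be small, and let $\delta_i=c\lambda^{-\alpha_i}$, $i=1,2,3$, where
\begin{equation}\label{constraints}
\begin{gathered}
\alpha_1,\alpha_2\ge0,\qquad0\le\alpha_3\le\min\{1/2,\alpha_1+\alpha_2\},\\
\alpha_1+\alpha_2+\min\{\alpha_1,\alpha_2\}+\alpha_3=1 .
\end{gathered}
\end{equation}
With the phases of Proposition \ref{resonant}, define
\[
f=\beta(y/\delta_2)\,\beta(w_1/\delta_3)\,e^{i\lambda\varphi_1},\qquad
g=\beta(x/\delta_1)\,\beta(w_2/\delta_3)\,e^{i\lambda\varphi_2}.
\]
Their supports have measures $O(\delta_2\delta_3)$ and $O(\delta_1\delta_3)$, respectively.

Let $|x|\le\delta_1$ and $|y|\le\delta_2$. The integrand of $T(f,g)(x,y)$ is supported in a $t$-interval of length $O(\delta_3)$ on which $\chi$ is close to $1$. On this interval $\lambda\Phi$ varies by
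\[
O\big(\lambda\delta_1\delta_2(\delta_1+\delta_2)\delta_3\big)=O(c^4).
\]
Since $\delta_1\delta_2\le c\delta_3$, all four cutoff functions equal $1$ on a subinterval of length $\approx\delta_3$. Therefore $|T(f,g)(x,y)|\gtrsim\delta_3$ if $c$ is small enough.

Now \eqref{smoothing} and \eqref{testnorm} give
\[
\delta_3(\delta_1\delta_2)^{1/p}\lesssim\lambda^{-s_1-s_2}(\delta_2\delta_3)^{1/p_1}(\delta_1\delta_3)^{1/p_2}.
\]
Letting $\lambda\to\infty$, we obtain
\[
s_1+s_2\le\frac{\alpha_1}{p_1}+\frac{\alpha_2}{p_2}+\alpha_3\Big(1-\frac1p\Big).
\]
The triples $(\alpha_1,\alpha_2,\alpha_3)$ given by
\[
(1,0,0),\quad(0,1,0),\quad(\tfrac13,\tfrac13,0),\quad(0,\tfrac12,\tfrac12),\quad(\tfrac12,0,\tfrac12),\quad(\tfrac15,\tfrac15,\tfrac25)
\]
satisfy \eqref{constraints}. They yield, in this order, the six numbers in the definition of $s_*(p_1,p_2)$.
\end{proof}

For $\gamma(t)=t^2$ and $t_0=1/2$, the same functions give the same lower bound for the average over $[0,1]$. Removing from $f$ the frequencies $|\xi_1|\le c'\lambda$, with $c'$ small, by a smooth cutoff changes $f$ by $O(\lambda^{-N})$ in $L^{p_1}$. This proves the last assertion of Corollary \ref{ergodic}.

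\subsection{Sharpness of the order $1/4$ and of the condition $\kappa\neq0$}

\begin{proof}[Proof of Theorem \ref{main-bounded} (2)]
Define the constants
\[
b=-r''(t_0)/\gamma''(t_0),\qquad a=r'(t_0)+b\gamma'(t_0).
\]
The first two derivatives of $r(t)+b\gamma(t)-at$ vanish at $t_0$. By \eqref{identities}, the third derivative there is $z(t_0)\kappa(t_0)$. Choose $\varphi_1,\varphi_2$ with
\[
\partial_1\varphi_1(X,y)=e^{aX+by},\qquad\partial_2\varphi_2(x,Y)=-C_1e^{ax+bY},
\]
where $C_1\gamma'(t_0)e^{b\gamma(t_0)}=e^{at_0}$. Then, uniformly for $(x,y)\in[0,1]^2$,
\[
\partial_t\Phi=e^{ax+by}\big(e^{at}-C_1\gamma'(t)e^{b\gamma(t)}\big)=O(|t-t_0|^{m-1}).
\]
Here we may take $m=4$ in general and $m=5$ if $\kappa(t_0)=0$.

Let $f=Ae^{i\lambda\varphi_1}$ and $g=Ae^{i\lambda\varphi_2}$, where $A\in C_c^\infty(\R^2)$ equals $1$ on a sufficiently large square. Put $\delta=c\lambda^{-1/m}$ with $c$ small. For $(x,y)\in[0,1]^2$, we have
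\begin{equation}\label{lowerbounded}
\Big|\int f(x+t,y)\,g(x,y+\gamma(t))\,\chi(t)\,\beta((t-t_0)/\delta)\,dt\Big|\gtrsim\delta .
\end{equation}
Write $\beta((t-t_0)/\delta)=\int\varrho(\nu)e^{i\nu t}\,d\nu$. Then $\|\varrho\|_{L^1}\lesssim1$ and $\int_{|\nu|>\lambda^{1/2}}|\varrho|\lesssim\lambda^{-1}$. With $f_\nu(x,y)=e^{i\nu x}f(x,y)$, the left hand side of \eqref{lowerbounded} is at most
\[
\int_{|\nu|\le\lambda^{1/2}}|\varrho(\nu)|\,|T(f_\nu,g)(x,y)|\,d\nu+O(\lambda^{-1}).
\]
The estimate \eqref{testnorm} holds for $f_\nu$ with $V=1$, uniformly for $|\nu|\le\lambda^{1/2}$. Integrating over $[0,1]^2$ and using \eqref{local}, we obtain $\lambda^{-1/m}\lesssim\lambda^{-s_1-s_2}+\lambda^{-1}$. Hence $s_1+s_2\le1/m$.
\end{proof}

The functions in this proof have a fixed compact support. Thus, if $\kappa(t_0)=0$, they also show that \eqref{smoothing} fails for $(p_1,p_2)=(2,4)$ and $s_1+s_2>1/5$. In particular, the condition $\kappa\ne0$ cannot be removed from Theorem \ref{main}.

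\end{document}
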